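# Smooth complete toric varieties that violate the hard Lefschetz theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge 7$ we construct a smooth complete toric variety on which no degree-two class satisfies the hard Lefschetz theorem. The weak Lefschetz property also fails, already at about one third of the dimension. So the perturbation of the rays in Adiprasito's Lefschetz theorem for complete fans cannot be omitted, even for smooth fans. We also show that smooth complete toric varieties of non-Kähler homotopy type exist exactly in dimensions $n\ge 3$. Both results transfer to the canonical foliations of LVMB manifolds.

## 1. Introduction

A *toric manifold* is a smooth complete complex toric variety. For a toric manifold $X$ of dimension $n$, write $A^k(X)=H^{2k}(X;\mathbb R)$. A class $\ell\in A^1(X)$ is a *Lefschetz class* if
$$\ell^{\,n-2k}\colon A^k(X)\to A^{n-k}(X)$$
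is bijective for all $k\le n/2$. No positivity is required of $\ell$.

### What was known

Ishida [Is] proved the conjecture of Cupit-Foutou and Zaffran [CZ] that the canonical foliation of an LVMB manifold is transversely Kähler exactly when its fan is polytopal. For polytopal fans the hard Lefschetz theorem holds [St, Mc, BZ]. Ishida's theorem concerns the given complex structure. It leaves open whether the topological consequences of a Kähler structure survive for non-polytopal fans.

Many of them do. The cohomology ring has the same presentation [IKP], and the Hodge decomposition holds [KP]. The strongest result is due to Adiprasito [Ad]: **after a small perturbation of its rays**, every complete simplicial fan has a Lefschetz class. See [PP, KX] for another approach. In particular, the Betti numbers of every toric manifold obey all the restrictions of the $g$-theorem.

Perturbing the rays changes the variety and its cohomology ring, so the following question remained.

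> Does every toric manifold have a Lefschetz class?

Failures of the Lefschetz property were known for other rings:

- special Artinian reductions of face rings of spheres [Ad];
- algebras of multi-fans, whose cones may overlap [AM];
- subalgebras generated by divisors on projective varieties [HW].

To my knowledge, no failure was known for a complete simplicial fan, and no toric manifold was known to have non-Kähler homotopy type.

### Results

The answer to the question is no.

**Theorem A.** *Let $n\ge 7$.*

1. *There is a toric manifold $X$ of dimension $n$ such that $\ell^{\,n-6}\colon A^3(X)\to A^{n-3}(X)$ is not bijective for any $\ell\in A^1(X)$.*
2. *There is a toric manifold $X$ of dimension $n$ such that $\ell\colon A^j(X)\to A^{j+1}(X)$ is not injective for any $\ell\in A^1(X)$ and any integer $j$ with $(n+2)/3\le j<n/2$.*

The range in (2) is nonempty for $n=7$ and for all $n\ge 9$. In these dimensions even the weak Lefschetz property fails.

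In higher dimensions, an arbitrarily large failure can be created at a single point of any toric manifold.

**Theorem B.** *Let $Y$ be a toric manifold of dimension $n\ge 11$, let $y\in Y$ be a torus-fixed point, and let $m\ge1$. There are a toric manifold $X$ and a toric birational morphism $X\to Y$, an isomorphism over $Y\setminus\{y\}$, such that*
$$\dim\ker\big(\ell^{\,n-10}\colon A^5(X)\to A^{n-5}(X)\big)\ge m\qquad\text{for every }\ell\in A^1(X).$$

Other obstructions to being Kähler appear earlier, and here we obtain the exact range of dimensions.

**Theorem C.** *For every $n\ge 3$ there is a toric manifold of dimension $n$ whose real cohomology ring is not isomorphic to that of any compact Kähler manifold. In particular, it is not homotopy equivalent to a compact Kähler manifold.*

This is sharp, since toric manifolds of dimension at most two are projective.

**Corollary D.** *For every $n\ge3$ there is an LVMB manifold whose canonical foliation has complex codimension $n$ and is not transversely Kähler for any transverse complex structure. For $n\ge7$ it can be chosen so that its basic cohomology has no Lefschetz class.*

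Section 6 adds a positive result, which shows that every toric threefold has a Lefschetz class. I do not know whether Lefschetz classes always exist in dimensions $4$, $5$ and $6$.

### The seven-dimensional example

Let $e_1,\dots,e_5,f_1,f_2$ be a basis of $\mathbb R^7$, with the indices of the $e_i$ taken modulo $5$. Consider the twelve vectors
$$v_i^{\pm}=\pm e_i-e_{i-1}-f_1-f_2\quad(1\le i\le5),\qquad f_1,\qquad f_2,$$
and the lattice they generate. Take all cones spanned by at most four of these vectors, never using both $v_i^+$ and $v_i^-$.

We will show that these cones form a smooth fan. The cohomology ring of every smooth completion surjects onto
$$\mathbb R[t_1,\dots,t_5]\big/\big((t_i^2-t_{i+1}^2)_{i}+(t_1,\dots,t_5)^5\big).$$
This ring has Hilbert function $1,5,11,15,16$. Since $15<16$, multiplication by a class in $A^1$ never maps $A^3$ onto $A^4$.

The construction rests on the identity $\sum_i(t_i^2-t_{i+1}^2)=0$, which is used twice. It makes the five quadrics dependent, so the ring is too large. It also forces one of the quadrics to be positive wherever they do not all vanish, and this keeps the cones from overlapping.

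## 2. Fans and their rings

Let $\Delta$ be a smooth fan for a lattice $N$, not necessarily complete, with primitive ray generators $v_u$. Define
$$A(\Delta)=\mathbb R[x_u]/(I+J),\qquad \deg x_u=1 .$$
Here $I$ is generated by the monomials $x_F=\prod_{u\in F}x_u$ for which $F$ is not the set of rays of a cone of $\Delta$. The ideal $J$ is generated by the forms $\sum_u\chi(v_u)x_u$ with $\chi\in N_{\mathbb R}^*$. Thus linear functionals on $A^1(\Delta)$ are the same as linear relations among the $v_u$.

We use two standard facts.

**(F1)** If $\Sigma$ is smooth and complete, then $A(\Sigma)=A(X_\Sigma)$ and the odd cohomology of $X_\Sigma$ vanishes. The element $x_u$ is the class of the invariant divisor $D_u$. See [CLS, §§12.3–12.4]. Consequently the ring is generated in degree one, it satisfies Poincaré duality, and each restriction $A(X_\Sigma)\to A(D_u)$ is onto.

**(F2)** Every smooth fan is a subfan of a smooth complete fan. Indeed, every rational fan has a rational completion [Sum, EI], and every rational fan has a smooth refinement containing all of its smooth cones [CLS, Theorem 11.1.9].

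Testing Lefschetz properties on a subcomplex is a familiar idea, used by Kalai and Adiprasito; see [Ad].

**Lemma 1.** *Let $\Delta$ be a subfan of a smooth fan $\Sigma$. There is a surjection of graded rings $A(\Sigma)\to A(\Delta)$. Hence, for $i<j$ and any $\ell\in A^1(\Sigma)$,*
$$\dim\operatorname{coker}\big(\ell^{\,j-i}\colon A^i(\Sigma)\to A^j(\Sigma)\big)\ \ge\ \dim A^j(\Delta)-\dim A^i(\Delta).$$

*Proof.* Send $x_u$ to $x_u$ if $u$ is a ray of $\Delta$, and to $0$ otherwise. This respects both ideals. The cokernel for $\Sigma$ then surjects onto the corresponding cokernel for $\Delta$. ∎

We describe fans by Gale duality. Let $\Lambda$ be a lattice generated by a finite family $(w_u)_{u\in E}$. Regard the $w_u$ as linear forms on $V=\operatorname{Hom}(\Lambda,\mathbb R)$, and put
$$w(t)=(w_u(t))_{u\in E},\qquad E^{\pm}(t)=\{u:\pm w_u(t)>0\}.$$
The surjection $\mathbb Z^E\to\Lambda$ splits, so
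$$N=\mathbb Z^E/w(\operatorname{Hom}(\Lambda,\mathbb Z))$$
is a lattice of rank $|E|-\operatorname{rk}\Lambda$. Let $v_u\in N$ be the image of the $u$-th basis vector. The real linear relations among the $v_u$ are exactly the vectors $w(t)$ with $t\in V$.

**Lemma 2.** *Let $K$ be a simplicial complex with vertex set $E$. Assume:*

- *(a) for every nonzero $t\in V$, at least one of $E^+(t)$ and $E^-(t)$ is not in $K$;*
- *(b) for every $F\in K$, the $w_u$ with $u\notin F$ generate $\Lambda$.*

*Then the cones $\operatorname{cone}(v_u:u\in F)$, for $F\in K$, form a smooth fan $\Delta$ with underlying complex $K$. Moreover, $x_u\mapsto w_u$ induces an isomorphism*
$$A(\Delta)\cong\mathbb R[V]\Big/\Big(\prod_{u\in F}w_u: F\notin K\Big).$$

*Proof.* By (b), the quotient of $N$ by the $v_u$ with $u\in F$ is free of rank $\operatorname{rk}N-|F|$. So these $v_u$ are part of a basis of $N$.

Suppose that $\sum\lambda_uv_u=\sum\mu_uv_u$, where $\lambda,\mu\ge0$ are supported on $F,G\in K$ respectively. Then $\lambda-\mu=w(t)$ for some $t$, with $E^+(t)\subseteq F$ and $E^-(t)\subseteq G$. By (a), $t=0$, so $\lambda=\mu$. Thus the cones of $F$ and $G$ meet exactly in the cone of $F\cap G$.

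Finally, the kernel of the linear map $x_u\mapsto w_u$ is the annihilator of $w(V)$. This annihilator is the degree-one part of $J$. ∎

## 3. The construction

Fix integers $r\ge1$, $p\ge1$ and $q\in\{0,1\}$. Put
$$s=2r+1,\qquad d=r+p .$$
Let $V=\mathbb R^s$, with coordinates $t_i$ indexed by $i\in\mathbb Z/s$. Let $\Lambda$ be the lattice of integer linear forms whose coefficients have even sum. Define
$$a_i=t_i+t_{i+1},\qquad b_i=t_i-t_{i+1}.$$

Choose forms $c_1,\dots,c_p\in\Lambda$ with positive coefficients such that, for every $\varepsilon\in\{\pm1\}^s$:

- **(C1)** each $c_j(\varepsilon)$ has the same sign as the odd integer $\sum_i\varepsilon_i$;
- **(C2)** if $p>r$, the integers $c_1(\varepsilon)/2,\dots,c_p(\varepsilon)/2$ are pairwise coprime.

Such forms exist. If $p\le r$, take every $c_j=2\sum_it_i$. If $p>r$, define successively
$$c_j=2t_1+2M_j\sum_it_i,$$
where $M_j\ge2$ is a common multiple of all the numbers $c_k(\varepsilon)/2$ with $k<j$ and $\varepsilon\in\{\pm1\}^s$. Then $c_j(\varepsilon)/2$ has the required sign and is congruent to $\pm1$ modulo each earlier value.

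If $q=1$, add one more form $c_0=-c_1$.

Let $E$ index these $2s+p+q$ forms. We use their names as labels, so equal forms with different names are different elements of $E$. Define
$$K=\big\{F\subseteq E:\ |F|\le d,\ \text{ and }\{a_i,b_i\}\not\subseteq F\text{ for all }i\big\}.$$

**Proposition 3.** *These data define a smooth fan $\Delta=\Delta(r,p,q)$ in a lattice of rank $2r+1+p+q$. In degrees at most $d$, the ring $A(\Delta)$ coincides with*
$$B=\mathbb R[t_1,\dots,t_s]/(t_i^2-t_{i+1}^2:\ i\in\mathbb Z/s),$$
*and*
$$\dim B^j=\sum_{i=0}^{j}\binom{2r}{i}.\tag{1}$$
*If $q=1$, the support of $\Delta$ lies in a strongly convex rational cone.*

*Proof.* **Condition (a).** Let $t\neq0$. We have
$$\sum_i a_i(t)b_i(t)=\sum_i(t_i^2-t_{i+1}^2)=0 .$$
If some summand is nonzero, then some summand is positive. For that $i$, the pair $\{a_i,b_i\}$ lies in $E^+(t)$ or in $E^-(t)$, and that set is not in $K$. (This sign argument is akin to the one in Broyden's theorem on orthogonal matrices [Br].)

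Otherwise all $|t_i|$ are equal. After scaling $t$ by a nonzero real number, we may assume that $t=\varepsilon\in\{\pm1\}^s$ and $\sum\varepsilon_i>0$. For each $i$, one of $a_i(\varepsilon),b_i(\varepsilon)$ is zero and the other is $2\varepsilon_i$. So at least $r+1$ of these forms are positive at $\varepsilon$. By (C1), so are $c_1,\dots,c_p$. Hence $|E^+(t)|\ge r+1+p>d$, and $E^+(t)\notin K$.

**Condition (b).** Let $F\in K$. For each $i=1,\dots,s-1$, choose one of $a_i,b_i$ outside $F$. The chosen forms vanish at some $\varepsilon\in\{\pm1\}^s$. Up to sign they are the forms $\varepsilon_it_i-\varepsilon_{i+1}t_{i+1}$, so they generate the kernel of the surjection
$$\Lambda\to\mathbb Z,\qquad g\mapsto g(\varepsilon)/2 .$$
It remains to show that the images of the forms outside $F$ generate $\mathbb Z$.

If $F$ is disjoint from some pair $\{a_i,b_i\}$, one member of that pair has image $\pm1$. Otherwise $F$ meets all $s$ pairs. Then $d\ge s$, so $p>r$, and at least $p-(d-s)=r+1\ge2$ of the forms $c_1,\dots,c_p$ lie outside $F$. By (C2), their images generate $\mathbb Z$.

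The case $F=\emptyset$ shows that the forms generate $\Lambda$. So Lemma 2 applies.

**The ring.** The nonfaces of size at most $d$ are those containing a pair $\{a_i,b_i\}$, and $a_ib_i=t_i^2-t_{i+1}^2$. Thus $A^j(\Delta)=B^j$ for $j\le d$.

The space $B^j$ is spanned by the monomials $t_1^{2k}\prod_{i\in S}t_i$ with $2k+|S|=j$. On the group $\{\pm1\}^s$ these restrict to distinct characters, so they form a basis. Therefore
$$\dim B^j=\binom sj+\binom s{j-2}+\cdots,$$
and Pascal's rule gives (1). We have also shown that an element of $B^j$ is determined by its values on $\{\pm1\}^s$.

**Strong convexity.** Let $q=1$ and suppose $w(t)\ge0$. Then $2t_i=a_i(t)+b_i(t)\ge0$ for all $i$, and $c_1(t)=0$. Since $c_1$ has positive coefficients, $t=0$. So the $v_u$ satisfy no nontrivial nonnegative relation, and they span a strongly convex cone. ∎

The example in the introduction is $\Delta(2,2,0)$. Its vectors satisfy the five independent relations
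$$v_i^++v_i^-+v_{i-1}^+-v_{i-1}^-+2f_1+2f_2=0,$$
and these are the values of $w$ on the standard basis of $V$.

## 4. Failure of the Lefschetz properties

**Proof of Theorem A.** (1) The fan $\Delta(2,n-5,0)$ lies in a lattice of rank $n$ and has $d=n-3\ge4$. Let $X$ be the toric manifold of a smooth completion, which exists by (F2). Formula (1) gives $\dim B^3=15$ and $\dim B^{n-3}=16$. By Lemma 1, the map $\ell^{\,n-6}\colon A^3(X)\to A^{n-3}(X)$ is never onto.

(2) Put $r=\lceil (n-1)/3\rceil$ and $p=n-2r-1$. Then $p\ge1$, and $d=n-r-1\le2r$. Let $X$ come from a smooth completion of $\Delta(r,p,0)$.

If $(n+2)/3\le j<n/2$, then $j\ge r+1$, so $n-j\le d\le 2r$. By Lemma 1 and (1), the cokernel of
$$\ell\colon A^{n-j-1}(X)\to A^{n-j}(X)$$
has dimension at least $\binom{2r}{n-j}>0$. Under Poincaré duality, this map is the transpose of $\ell\colon A^j(X)\to A^{j+1}(X)$. So the kernel of the latter has dimension at least $\binom{2r}{n-j}$. ∎

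**Remark.** This is consistent with [Ad]. A generic perturbation of the rays of $\Delta(2,2,0)$ turns the five quadrics $a_ib_i$ into a regular sequence. The Hilbert function then drops from $1,5,11,15,16$ to $1,5,10,10,5$, and the obstruction disappears.

**Proof of Theorem B.** Take $\Delta=\Delta(3,n-8,1)$. It lies in a lattice of rank $n$ and has $d=n-5\ge6$. By (1),
$$\dim A^5(\Delta)=63,\qquad \dim A^{n-5}(\Delta)=64.$$

By toric resolution, every full-dimensional rational cone contains a smooth full-dimensional cone. Apply this to the dual of the strongly convex cone in Proposition 3. It follows that the support of $\Delta$ lies in a smooth $n$-dimensional cone.

Let $\tau$ be the maximal cone of the fan $\Sigma_Y$ that corresponds to $y$. Choose smooth $n$-dimensional cones $\tau_1,\dots,\tau_m\subset\operatorname{int}(\tau)\cup\{0\}$ that pairwise meet only at $0$. Lattice isomorphisms place a copy $\Delta_i$ of $\Delta$ inside each $\tau_i$. Then
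$$(\Sigma_Y\setminus\{\tau\})\cup\Delta_1\cup\dots\cup\Delta_m$$
is a smooth fan. Let $\Sigma$ be a smooth completion of it, and put $X=X_\Sigma$.

The support of $\Sigma_Y\setminus\{\tau\}$ is the complement of $\operatorname{int}(\tau)$, so all other cones of $\Sigma$ lie in $\tau$. We obtain a toric birational morphism $X\to Y$ that is an isomorphism over $Y\setminus\{y\}$.

The $\Delta_i$ have disjoint sets of rays. Hence $A^j(X)\to\bigoplus_iA^j(\Delta_i)$ is onto for every $j\ge1$. So the cokernel of $\ell^{\,n-10}\colon A^5(X)\to A^{n-5}(X)$ has dimension at least $m(64-63)=m$. By Poincaré duality, the kernel has the same dimension. ∎

## 5. Non-Kähler cohomology rings

We now prove Theorem C. Suppose the cohomology ring $A$ of an $n$-dimensional toric manifold is isomorphic, as a graded real algebra, to $H^*(Z;\mathbb R)$ with $Z$ compact Kähler. Then $Z$ is connected and has dimension $n$.

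Let $\delta$ act on $H^{\mu,\nu}(Z)$ as multiplication by $\sqrt{-1}\,(\mu-\nu)$. This defines a real, degree-preserving derivation of $A$. Its eigenvalues are purely imaginary, and its kernel on $A^k$ consists of the classes of type $(k,k)$. In particular, $\delta$ vanishes on $A^n$.

We will use the ring structure to force certain classes into $\ker\delta$. This follows the method of Deligne and Voisin [Vo].

### 5.1. Dimensions $n\ge4$

**The variety.** Let $\Delta=\Delta(1,n-2,0)$. It lies in a lattice of rank $n+1$ and has $d=n-1$. We have $\dim B^1=3$, and $\dim B^j=4$ for $j\ge2$.

Take a smooth completion of $\Delta$. Star-subdivide each of its cones outside $\Delta$ at the sum of the primitive generators, in order of decreasing dimension. The result is a smooth complete fan $\Sigma\supset\Delta$, the barycentric subdivision relative to $\Delta$. Call two rays *adjacent* if they span a cone. Then:

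- **(S1)** a cone of $\Sigma$ whose rays all lie in $E$ belongs to $\Delta$;
- **(S2)** the rays in $E$ adjacent to a given ray outside $E$ are linearly independent.

Property (S2) holds because these rays lie in the cone whose barycenter spans the given ray.

Put $X=X_\Sigma$, and let $Y=D_{c_1}\subset X$. This is a toric manifold of dimension $n$. Write $\rho\colon A(X)\to A(Y)$ for the restriction map.

**A subspace with zero multiplication.** Let $\Gamma$ be a set of four representatives of $\{\pm1\}^3/\pm1$. For $\varepsilon\in\Gamma$ and $j\le n-1$, evaluation at $\varepsilon$ gives a map
$$\operatorname{ev}_\varepsilon\colon A^j(X)\to B^j\to\mathbb R .$$
These maps are multiplicative in this range of degrees. By Poincaré duality, there is a unique $\alpha_\varepsilon\in A^2(X)$ with
$$\int_X\alpha_\varepsilon f=\operatorname{ev}_\varepsilon(f)\qquad\text{for all }f\in A^{n-1}(X).$$

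*Claim: $\alpha_\varepsilon\alpha_{\varepsilon'}=0$ for all $\varepsilon,\varepsilon'\in\Gamma$.*

The class $\alpha_\varepsilon$ is annihilated by the hyperplane $\ker\operatorname{ev}_\varepsilon\subset A^1(X)$. If $\varepsilon\ne\varepsilon'$, the two hyperplanes are distinct, so all of $A^1(X)$ annihilates $\alpha_\varepsilon\alpha_{\varepsilon'}$. This product has degree $4<n+1$, so it is zero by (F1).

For the square we use the displacement rule of Fulton and Sturmfels [FS]. The Minkowski weight of a class records its integrals over the orbit closures of the appropriate dimension, and it determines the class. The rule expresses each value of the weight of a product as a sum over pairs of cones $\tau,\tau'$. Here $\tau$ and $\tau'$ lie in the supports of the two factors' weights and satisfy $\tau\cap(\tau'+v)\ne\emptyset$, where $v$ is a fixed generic vector.

Put $S_\varepsilon=\{u\in E:w_u(\varepsilon)\ne0\}$. This set has $n+1$ elements and supports the relation $w(\varepsilon)$. So its rays span a proper subspace $H$. The weight of $\alpha_\varepsilon$ on an $(n-1)$-dimensional cone with ray set $F$ is $\operatorname{ev}_\varepsilon(x_F)$, which vanishes unless $F\subseteq S_\varepsilon$. Thus the weight is supported in $H$. For $v\notin H$ no pair of cones contributes, and $\alpha_\varepsilon^2=0$. This proves the claim.

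Put $\gamma_\varepsilon=\rho(\alpha_\varepsilon)$. Then
$$\int_Y\gamma_\varepsilon\,\rho(f)=c_1(\varepsilon)\operatorname{ev}_\varepsilon(f)\qquad\text{for all }f\in A^{n-2}(X),\tag{2}$$
and $c_1(\varepsilon)\neq0$. The four evaluations are linearly independent on $B^{n-2}$. So the $\gamma_\varepsilon$ span a four-dimensional space $W\subset A^2(Y)$ with $W\cdot W=0$.

Let $\ell\in A^1(Y)$. By (2), for each $\gamma\in W$ the functional $f\mapsto\int_Y\ell^{\,n-3}\gamma\,\rho(f)$ on $A^1(X)$ factors through $B^1$. Since $\dim B^1=3$ and $\rho$ is onto, we conclude:
$$\text{for every }\ell\in A^1(Y)\text{ there is }0\ne\gamma\in W\text{ with }\ell^{\,n-3}\gamma=0\text{ and }\gamma^2=0.\tag{3}$$

**The Hodge type of $W$.** Suppose that $A(Y)\cong H^*(Z;\mathbb R)$, and fix $\varepsilon\in\Gamma$. Multiplying by powers of $x_{c_1}$ and using (2), we see that $\operatorname{ev}_\varepsilon$ descends to $A^j(Y)$ for $j\le n-2$. Denote it by $\pi$ on $A^1(Y)$, and put $\pi'=\pi\circ\delta$. Write $\bar x_u=\rho(x_u)$.

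Let $z$ be a ray of $\Sigma$ outside $S_\varepsilon$. Then some $u\in S_\varepsilon$ is not adjacent to $z$. If $z\in E$, take the other member of its pair $\{a_i,b_i\}$ and use (S1). If $z\notin E$, use (S2) and the linear dependence of $S_\varepsilon$.

Apply $\delta$ and then $\operatorname{ev}_\varepsilon$ to the equation $\bar x_u\bar x_z=0$. This gives
$$\pi'(\bar x_u)\pi(\bar x_z)+\pi(\bar x_u)\pi'(\bar x_z)=0 .$$
Since $\pi(\bar x_z)=0$ and $\pi(\bar x_u)\neq0$, we get $\pi'(\bar x_z)=0$.

Thus $\pi'\circ\rho$ is a linear relation among the rays that is supported on $S_\varepsilon$. It has the form $w(t)$, where $t$ is killed by the three forms outside $S_\varepsilon$. Hence $t\in\mathbb R\varepsilon$, and $\pi\circ\delta=\lambda\pi$ for some real $\lambda$. The eigenvalues of $\delta$ are purely imaginary, so $\lambda=0$.

Now let $f$ be a product of $n-2$ elements of $A^1(Y)$. By (2) and the Leibniz rule,
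$$\int_Y\delta(\gamma_\varepsilon)f=-\int_Y\gamma_\varepsilon\,\delta(f)=0 .$$
So $\delta\gamma_\varepsilon=0$, and $W$ consists of real classes of type $(2,2)$.

Take $\ell$ in (3) to be a Kähler class of $Z$. Then $\gamma$ is a nonzero real primitive class of type $(2,2)$ with $\int_Z\ell^{\,n-4}\gamma^2=0$. This contradicts the Hodge–Riemann relations. ∎

### 5.2. Dimension three

Suyama [Suy] proved that every simplicial $2$-sphere with at most $18$ vertices underlies a smooth complete fan. Let $X$ be a toric threefold whose sphere is the boundary of the icosahedron, and put $A=A(X)$. Then $\dim A^1=9$.

Delaunay [De] used Mori theory to show that a smooth projective toric threefold has a ray with at most four neighbours. We adapt that idea so that it depends only on the cohomology ring.

The icosahedron has no induced $4$-cycle, and every set of pairwise adjacent vertices is a face. A nonzero linear relation among the rays cannot be supported on a face. Therefore:

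$(*)$ Every nonzero functional on $A^1$ is nonzero on both $x_u$ and $x_{u'}$ for some distinct non-adjacent vertices $u,u'$.

**Step 1. For every nonzero $a\in A^1$, the map $a\colon A^1\to A^2$ has rank at least three.**

Let $U$ be the quotient of $A^1$ by the kernel of this map. By (F1), $U\neq0$, and $U$ carries the nondegenerate form $(x,y)\mapsto\int_X axy$. Let $y_u$ be the image of $x_u$ in $U$. Distinct non-adjacent vertices give orthogonal vectors.

By $(*)$, there are distinct non-adjacent $u,u'$ with $y_u,y_{u'}\neq0$. This excludes $\dim U=1$.

Suppose that $\dim U=2$. The lines $L=\mathbb Ry_u$ and $L'=\mathbb Ry_{u'}$, which may coincide, satisfy $L'=L^\perp$. Apply $(*)$ to a functional on $U$ with kernel $L$. We get distinct non-adjacent $z,z'$ with $y_z,y_{z'}\notin L$. Since $y_z\perp y_{z'}$, neither vector lies in $L'$. So each of $y_z,y_{z'}$ pairs nontrivially with each of $y_u,y_{u'}$. Then $u,z,u',z'$ is an induced $4$-cycle, a contradiction.

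**Step 2. If $A\cong H^*(Z;\mathbb R)$ with $Z$ compact Kähler, then $h^{2,0}(Z)=0$.**

Fix a vertex $u$, and let $O$ be the set of six vertices outside its closed star. Put $a=\delta x_u$. For $z,z'\in O$, apply $\delta$ to $x_ux_z=0$ and multiply by $x_{z'}$. This gives $ax_zx_{z'}=0$.

Thus, for $z\in O$, the functional $f\mapsto\int_X ax_zf$ is a relation supported on the neighbours of $z$ outside $O$. These neighbours form an edge or the empty set. Hence $ax_z=0$.

The quotient $A/(x_z:z\in O)$ is the ring of the closed star of $u$, which is isomorphic to $A(D_u)$. Its degree-two part has dimension one. By Poincaré duality, the common annihilator in $A^1$ of the $x_z$ with $z\in O$ is a line. That line is $\mathbb Rx_u$.

So $x_u$ is an eigenvector of $\delta$ with a real eigenvalue, and $\delta x_u=0$. As $u$ was arbitrary, $H^2(Z)$ is entirely of type $(1,1)$.

**Step 3. The contradiction.**

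By Kodaira's embedding theorem, $Z$ is projective, with Picard number $9$. Its odd cohomology vanishes, so $\chi(\mathcal O_Z)=1$. By Riemann–Roch, $K_Z\cdot c_2(Z)=-24$. Miyaoka [Mi] proved that $K_Z\cdot c_2(Z)\ge0$ for a smooth projective threefold with nef $K_Z$. So $K_Z$ is not nef.

By Mori [Mo], there is an extremal contraction $\varphi\colon Z\to Z'$, where $Z'$ has Picard number $8$. In particular $\dim Z'\ge2$. Mori's classification leaves two cases.

- *$\varphi$ is a conic bundle over a smooth surface.* Then $H^2(Z;\mathbb R)=\varphi^*H^2(Z';\mathbb R)+\mathbb RK_Z$. Let $a$ be the pullback of an ample class. The image of multiplication by $a$ lies in the span of $aK_Z$ and the class of a fibre.
- *$\varphi$ contracts a divisor $D$ that is a $\mathbb P^1$-bundle over a smooth curve, a plane, or an irreducible quadric surface.* Then $D$ has a resolution $\widetilde D$ with $b_2(\widetilde D)\le2$. Multiplication by $a=[D]$ factors through $H^2(\widetilde D;\mathbb R)$.

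In both cases $a\ne0$ and multiplication by $a$ has rank at most two. This contradicts Step 1, and completes the proof of Theorem C. ∎

## 6. Foliations, and a positive result

**Proof of Corollary D.** We use the standard torus bundle over a toric manifold [MV, CZ], in the language of [Is, §5]. Let $X=X_\Sigma$ have dimension $n$. List its primitive ray generators, and append one or two zero vectors to obtain $v_1,\dots,v_m$ with $m-n$ even. Let $\mathfrak k$ be the kernel of the resulting map $\mathbb R^m\to N_{\mathbb R}$.

Choose a complex subspace $\mathfrak h\subset\mathfrak k\otimes\mathbb C$ that maps isomorphically onto $\mathfrak k$ under taking real parts. An eigenspace of any complex structure on $\mathfrak k$ will do. Let $U\subset\mathbb C^m$ be the set of points whose zero coordinates index the rays of a cone of $\Sigma$. Then $M=U/\exp\mathfrak h$ is an LVMB manifold. The leaves of its canonical foliation are the images of the orbits of $\exp(\mathfrak k\otimes\mathbb C)$.

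Since $\mathbb Z^m\to N$ is onto, this group is the full kernel of $(\mathbb C^*)^m\to N\otimes\mathbb C^*$. By the Cox construction [CLS, §5.1], the leaves are the connected fibres of a smooth bundle $M\to X$.

Thus the basic cohomology ring is $H^*(X;\mathbb R)$. Also, any transversely Kähler structure descends to a Kähler structure on the smooth manifold underlying $X$. Now apply Theorems A and C. ∎

The next proposition shows that a toric manifold without a Lefschetz class must contain a non-projective invariant divisor. Its proof modifies McMullen's inductive step [Mc]: differentiation replaces the positivity of the coefficients of an ample class.

**Proposition 4.** *If every invariant prime divisor of a toric manifold $X$ is projective, then a general element of $A^1(X)$ is a Lefschetz class. In particular, this holds whenever $\dim X\le3$.*

*Proof.* Let $n=\dim X$ and $k<n/2$. The determinant of $\ell^{\,n-2k}\colon A^k\to A^{n-k}$ is a polynomial in $\ell$. Suppose it vanishes identically. Linear algebra over the field of rational functions then gives a nonzero polynomial map $a\colon A^1\to A^k$ with $\ell^{\,n-2k}a(\ell)=0$.

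Differentiate the identity $\int_X\ell^{\,n-2k}a(\ell)^2=0$ in the direction $x_u$. The term containing the derivative of $a$ vanishes, and we get
$$\int_{D_u}\ell^{\,n-1-2k}a(\ell)^2=0 .$$
For $\ell$ in a nonempty open set, $\ell|_{D_u}$ is a Kähler class. For such $\ell$, the class $a(\ell)|_{D_u}$ is real, primitive and of type $(k,k)$. By the Hodge–Riemann relations it is zero.

Hence $x_ua(\ell)=0$ on an open set, and therefore identically. This holds for every $u$, so $a=0$ by (F1), a contradiction. ∎
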